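\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\Det}{Det}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\B}{\mathbb B}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\E}{\mathsf E}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}

\title[Local rigidity among measurable metrics]{Local rigidity and stability of conformally Euclidean metrics among measurable metrics}
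\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that smooth conformally Euclidean metrics are locally rigid in the $L^\infty$ topology for the anisotropic Calder\'on problem in dimensions $n\ge3$. A measurable metric which is uniformly close to such a metric $g_0$, and has the same Dirichlet-to-Neumann map, is the pullback of $g_0$ by a bi-Lipschitz homeomorphism fixing the boundary. This follows from a logarithmic stability estimate for Green's operators which requires no a priori regularity.
\end{abstract}
\maketitle

\section{Introduction}
Throughout, $n\ge3$, $M$ is a compact domain in $\R^n$ with smooth boundary, and $\mathsf e$ is the Euclidean metric. A \emph{measurable metric} is a measurable field $g$ of positive definite symmetric matrices with $g,g^{-1}\in L^\infty$. Put $A_g=\sqrt{\det g}\,g^{-1}$ and $L_A=-\diver A\nabla$. The Dirichlet-to-Neumann (DN) map $\Lambda_g\colon H^{1/2}(\partial M)\to H^{-1/2}(\partial M)$ is given by
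\[
\langle\Lambda_g(u|_{\partial M}),v|_{\partial M}\rangle=\int_MA_g\nabla u\cdot\nabla v,\qquad u,v\in H^1(M),\quad L_{A_g}u=0 .
\]
For smooth $g$ it carries the same information as $u|_{\partial M}\mapsto\partial_{\nu_g}u$, since either map determines the boundary metric.

Mu\~noz-Thon and Stefanov \cite[Theorem~2]{MS} proved that a smooth conformally Euclidean metric is determined, up to isometry, among the smooth metrics close to it in $H^s$, for an integer $s>n/2+1$. We replace $H^s$ by $L^\infty$ and drop every regularity assumption on the unknown metric.

\begin{theorem}\label{thm1}
Let $g_0=e^{2c}\mathsf e$ with $c\in C^\infty(M)$. There is $\eps_0=\eps_0(M,g_0)>0$ with the following property. If $g$ is a measurable metric on $M$ and
\[
\|g-g_0\|_{L^\infty(M)}<\eps_0,\qquad\Lambda_g=\Lambda_{g_0},
\]
then $g=\Phi^*g_0$ almost everywhere, for a bi-Lipschitz homeomorphism $\Phi\colon M\to M$ fixing $\partial M$ pointwise. If $g$ is smooth, then $\Phi$ is a smooth diffeomorphism.
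\end{theorem}

Conversely, every such pullback has the DN map of $g_0$.

Let us describe the argument. Write $B$ for the perturbation of the conductivity. The proof in \cite{MS} uses exponential solutions with frequencies up to a small multiple of $\|B\|_{L^\infty}^{-1}$, and controls the rest of $B$ by its derivatives. A measurable $B$ may be concentrated at a much larger frequency $\tau$, where no Carleman estimate is available. At that frequency we use a Fredholm determinant built from Faddeev's Green's operator with weight $e^{a\cdot x}$. Equality of the DN maps says that the determinant does not depend on $a$. Its logarithm can be bounded \emph{from above} by its Taylor polynomial of degree two plus a small error, even when the Born series diverges. After averaging over $|a|=\tau$ and subtracting the value at $a=0$, the quadratic term is a negative multiple of the squared size of $B$ at frequency $\tau$. This sum rule forces $B$ to vanish.

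Two more points need attention. Harmonic coordinates of a measurable metric need not be injective, so we regularize them at a variable stopping scale. Also, a nonconstant background produces a term in the sum rule which is linear in $B$. We show that this term sees only low frequencies, where $B$ is quadratically small.

The argument is quantitative. Extend $c$ to a function in $C_0^\infty(\R^n)$, and extend $g$ by $g_0$ outside $M$. Let $L_A^{-1}$ denote the inverse of $L_A\colon\dot H^1(\R^n)\to\dot H^{-1}(\R^n)$. Our main result is the following.

\begin{theorem}\label{thm2}
There are $\eps_0,C>0$ and a ball $\B\supset M$, depending only on $M$ and $g_0$, for which the following holds. Let $g$ be a measurable metric with
\[
\|g-g_0\|_{L^\infty(M)}<\eps_0,\qquad\|\Lambda_g-\Lambda_{g_0}\|_{H^{1/2}\to H^{-1/2}}\le d,\qquad0<d<\eps_0 .
\]
Then there is a homeomorphism $\Phi$ of $\R^n$, equal to the identity outside $\B$, such that $\Phi$ and $\Phi^{-1}$ are $2$-Lipschitz,
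\[
\|\Phi-\Id\|_{L^2(\R^n\setminus M)}\le C|\log d|^{-3/4},
\]
and, for all $\varphi\in C_0^\infty(\B)$,
\[
\big\|L_{A_{\Phi_*g}}^{-1}\varphi-L_{A_{g_0}}^{-1}\varphi\big\|_{L^2(\B)}\le C|\log d|^{-3/4}\|\varphi\|_{C^3}.
\]
\end{theorem}

We compare Green's operators because, without a priori regularity, the coefficients may converge only in the sense of homogenization; see \cite{FKR}. We do not claim that the exponent $3/4$ is optimal. The theorems say nothing about metrics far from $g_0$. We have not been able to extend them to general smooth backgrounds: the sign in the sum rule comes from averaging linear weights over all directions.

\subsection*{Previous work}
The problem goes back to Calder\'on \cite{Cal}. Sylvester and Uhlmann \cite{SU} solved it for smooth scalar conductivities, and Lipschitz ones were treated in \cite{HT,CR}. For analytic metrics see \cite{LeeU,LaU}. In the plane, uniqueness holds for measurable anisotropic conductivities \cite{ALP}.

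The closest earlier results are those of \cite{MS} and of Lin \cite{Lin}, who independently treated the Euclidean background. Both require smallness of at least $n/2+1$ derivatives. Uniqueness for arbitrary pairs of smooth metrics has since been proved by OpenAI \cite{OAI1}, and lower order terms were added in \cite{CFKU}. Those proofs rest on unique continuation, which fails already for H\"older continuous metrics \cite{Mil}, and they do not apply in our class. Moreover, uniqueness fails for some pairs of measurable scalar conductivities in dimension three \cite{OAI2}. For logarithmic stability of regular scalar conductivities, and its optimality, see \cite{Ale,Man}.

We take from \cite{MS} the gauge defined by a harmonic embedding, the idea of estimating the divergence in that gauge, and the description of the kernel of the linearization. The Green's operators are Faddeev's \cite{Fad}, and their determinants appear in \cite{NK}. Sum rules are classical in one dimension \cite{ZF,KS}. The spaces in Section~\ref{sec-green}, and the use of averaging over $a$, come from \cite{HT}. The gauge construction combines excess decay, as in homogenization \cite{AL}, with a stopping argument, as in Lipschitz truncation \cite{AF}.

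\section{Proof of Theorem~\ref{thm1}}
Assume Theorem~\ref{thm2} and apply it with a sequence $d_j\to0$. A subsequence of the maps $\Phi_j$ converges uniformly, together with the inverses, to a bi-Lipschitz homeomorphism $\Phi$. It is the identity outside $M$, and hence on $\partial M$.

For $\varphi\in C_0^\infty(\B)$ put $\Phi_j^*\varphi=(\varphi\circ\Phi_j)|\det D\Phi_j|$. These functions converge to $\Phi^*\varphi$ weakly in $L^2(\B)$, hence strongly in $\dot H^{-1}$. Since
\[
\langle L_{A_{\Phi_{j*}g}}^{-1}\varphi,\varphi'\rangle=\langle L_{A_g}^{-1}\Phi_j^*\varphi,\Phi_j^*\varphi'\rangle,
\]
we get $L_A^{-1}\varphi=L_{A_{g_0}}^{-1}\varphi$ in $\B$, where $A=A_{\Phi_*g}$. Taking $\varphi=L_{A_{g_0}}f$ gives $L_Af=L_{A_{g_0}}f$ for all $f\in C_0^\infty(\B)$. Test this with $\bar f$ for $f=\phi e^{i\lambda x\cdot\xi}$ and let $\lambda\to\infty$ to obtain $A=A_{g_0}$. As $n\ge3$, this means $g=\Phi^*g_0$.

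Let $F$ be the embedding in (F1) below. If $g$ is smooth, then $F\circ\Phi$ is $g$-harmonic with smooth boundary values. It is therefore smooth on $M$, and so is $\Phi$. \qed

\section{Proof of Theorem~\ref{thm2}}
\subsection*{Preliminaries}
Put $\gamma=e^{(n-2)c}$, $L=L_{\gamma\Id}$ and $G_0=L^{-1}$. We call $h$ \emph{harmonic} if $Lh=0$. Let $\B_j=\{|x|<jR\}$, where $R\ge1$ is so large that $\B_1$ contains $M$ and the support of $c$. The ball in the theorem is $\B_2$. Other balls are written $\B(x,t)$.

We assume $\|A_g-\gamma\Id\|_{L^\infty}\le\eps$ and $d\le\eps$, with $\eps$ small, and set
\[
\eta=\eps^{1/n},\qquad\delta=\eta^{1/3}.
\]
Constants implicit in $\lesssim$ and $O(\cdot)$ depend only on $M$ and $\gamma$. Pairings are bilinear. An unlabelled norm is the $L^2$ norm or the operator norm, and $\|f\|_{j,\lambda}=\|\langle D/\lambda\rangle^jf\|$ for $\lambda\ge1$. Multiplication by a fixed function with bounded derivatives is bounded in these norms, uniformly in $\lambda$.

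We write $(\nabla X)^{ij}=\partial_iX^j$ and $(\diver H)^j=\partial_iH^{ij}$. A compactly supported tensor $H$ is identified with the form $H(f,f')=\int H\nabla f\cdot\nabla f'$. For a compactly supported vector field $Y$, the tensor $\mathcal GY=\gamma(\nabla Y+\nabla Y^\top)-\diver(\gamma Y)\Id$ satisfies
\begin{equation}\label{pot}
(\mathcal GY)(f,f')=\langle Y\cdot\nabla f,Lf'\rangle+\langle Lf,Y\cdot\nabla f'\rangle .
\end{equation}

We use four known facts about the background.
\begin{enumerate}
\item[(F1)] There is an embedding $F\colon\B_5\to\R^N$ with harmonic components; see \cite{GW} and \cite[Lemma~3.1]{MS}.
\item[(F2)] Fix $j$. If $\zeta\in\C^n$, $\zeta\cdot\zeta=0$ and $|\zeta|$ is large, there is a harmonic $h_\zeta=\gamma^{-1/2}e^{x\cdot\zeta}(1+O(|\zeta|^{-1}))$, with the remainder measured in $C^j(\overline\B_3)$. For $\psi\in C_0^\infty(\B_3)$, the equation $Lf=e^{x\cdot\zeta}\psi$ has a solution with $\|e^{-x\cdot\zeta}f\|_{H^j(\B_3)}\le C_j\|\psi\|_{H^j}$. See \cite{SU} and \cite[Lemma~3.6 and its proof]{MS}.
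\item[(F3)] For each unit $v\in\R^n$ there is a bounded number of pairs of null vectors $z,z'\in\C^n$ of length $\sqrt2$, with $z+z'=-iv$, such that $|S|\lesssim\sum|Sz\cdot z'|+|Sv|$ for all complex symmetric matrices $S$; see \cite[Lemma~3.9]{MS}.
\item[(F4)] If $H\in L^2(\B_3)$ is real and symmetric, and $H(h,h')=0$ for all harmonic $h,h'\in C^\infty(\overline\B_3)$, then $H=\mathcal GY$ for some $Y\in H^1_0(\B_3;\R^n)$; see \cite[Proposition~3.16]{MS}.
\end{enumerate}
Let $P=(DF^\top DF)^{-1}DF^\top$, with columns $P_\alpha$, so that $\sum_\alpha P_\alpha\otimes\nabla F^\alpha=\Id$. Let $\pi$ be the nearest-point projection onto the image of $F$, followed by $F^{-1}$. It is smooth near $F(\overline\B_4)$, and $D\pi(F(x))=P(x)$.

For a harmonic $h\in H^1(\B_3)$, let $u$ equal $h$ outside $M$ and solve $L_{A_g}u=0$ in $M$ with the same trace. The distribution $L_{A_g}u$ on $\B_3$ is $(\Lambda_g-\Lambda_{g_0})h$, carried by $\partial M$. Thus $A=A_g$ has the following property.
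\begin{enumerate}
\item[(D)] For every harmonic $h\in H^1(\B_3)$ there is $u\in H^1(\B_3)$ such that $u-h$ and $L_Au$ are supported in $\overline\B_2$, and $\|L_Au\|_{H^{-1}}\lesssim d\|h\|_{H^1(\B_3)}$.
\end{enumerate}
This property is preserved by uniformly bi-Lipschitz changes of variables which are the identity outside $\B_2$.

\subsection{The harmonic gauge}
\begin{lemma}\label{gauge}
There are a homeomorphism $\Phi$ of $\R^n$ equal to the identity outside $\B_2$, a function $r\colon\R^n\to[d,\eta]$, and fields $X\in H^1(\R^n;\R^n)$, $Z\in H^1(\R^n;\R^N)$ supported in $\B_2$, such that $\Phi$, $\Phi^{-1}$ and $r$ are $2$-Lipschitz and the following holds with
\[
A=A_{\Phi_*g},\qquad B=A-\gamma\Id,\qquad\sigma=B+A\nabla X .
\]
\begin{enumerate}
\item[(i)] $|B|\lesssim\delta$, $|X|\lesssim\eta r$, and $\avg_{\B(x,r(x)/8)}|\nabla X|^2\lesssim\eta^2$ for all $x$.
\item[(ii)] $PZ=0$, and $\ell=L_A(F+X\cdot\nabla F+Z)$ is supported in $\overline\B_2$, with $|\ell|\lesssim d$.
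\item[(iii)] $|\{r>1/\lambda\}|\lesssim\delta^{-2}(\|\sigma\|_{-1,\lambda}^2+\|\nabla Z\|^2)$ for $1\le\lambda\le1/d$.
\item[(iv)] $\|\Phi-\Id\|_{L^2(\R^n\setminus M)}\lesssim d+\eta\|r\|_{L^2(\B_2)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\chi^0=L_{A_g}^{-1}\diver((A_g-\gamma\Id)\nabla F)$. The energy estimate and the De Giorgi--Stampacchia bound give $\|\nabla\chi^0\|+\|\chi^0\|_{L^\infty}\lesssim\eps$. If $u$ is the function attached to $h=F$ above, then $\chi^0=u-F-L_{A_g}^{-1}(L_{A_g}u)$. Hence $\|\chi^0\|_{L^2(\B_3\setminus M)}\lesssim d$, and $\chi^0$ is harmonic outside $M$. Multiply $\chi^0$ by a cutoff equal to one on $\B_1$ and supported in $\B_{3/2}$. The result $\chi$ satisfies
\[
L_{A_g}\chi=\diver((A_g-\gamma\Id)\nabla F)+\ell^0,\qquad|\ell^0|\lesssim d .
\]

\emph{The stopping scale.} Let $\chi_t$ be the convolution of $\chi$ with a radial mollifier supported in $\B(0,t)$, and put
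\[
E(x,t)^2=\avg_{\B(x,t)}|D\chi-D\chi_t(x)|^2 .
\]
For $t\le\eta$ we have $|A_g-\gamma(x)\Id|\lesssim\eta$ on $\B(x,t)$. Comparing $\chi$ with the solution of Laplace's equation in that ball having the same trace gives, for $0<\theta<1/2$,
\begin{equation}\label{exc}
E(x,\theta t)\le C\theta E(x,t)+C_\theta\eta\big(1+E(x,t)+|D\chi_t(x)|\big).
\end{equation}
Fix $\theta$ with $C\theta\le1/4$. For $\theta\eta\le t\le\eta$ we have $E+|D\chi_t|\lesssim\eps\eta^{-n/2}\le\eta$.

Call $(x,t)\in\B_2\times[d,\eta]$ \emph{bad} if
\[
\dist\big(DF(x)+D\chi_t(x),\,DF(x)SO(n)\big)\ge\delta .
\]
The bad pairs form a compact set, on which $t<\eta/2$. Define the $1$-Lipschitz function
\[
r_0(x)=\max\Big(d,\ \max_{(x',t)\text{ bad}}(t-|x-x'|)\Big)\le\eta/2 .
\]
For $r_0(x)\le t\le\eta$ the distance above is at most $\delta$, so $|D\chi_t(x)|\lesssim1$. Iteration of \eqref{exc} then gives $E(x,t)\lesssim\eta$ in this range.

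\emph{The change of variables.} Put $\tilde\chi(x)=\chi_{r_0(x)}(x)$. Fix $x_0$, and let $t=r_0(x_0)$ and $J=D\chi_t(x_0)$. We have $E(x_0,2t)\lesssim\eta$. Also, $\partial_t\chi_t$ vanishes if $\chi$ is affine, because the mollifier is radial. Therefore
\begin{equation}\label{loc}
D\tilde\chi=J+O(\eta)\ \text{ on }\B(x_0,t/2),\qquad\avg_{\B(x_0,t/2)}|D(\chi-\tilde\chi)|^2\lesssim\eta^2 .
\end{equation}
The function $v=\chi-\chi_t(x_0)-J(x-x_0)$ has mean zero against the mollifier, and $L_{A_g}v=\diver(O(\eta))+\ell^0$ in $\B(x_0,t)$. Local boundedness of solutions and Poincar\'e's inequality yield $|v(x_0)|\lesssim\eta t$. Thus $|\chi-\tilde\chi|\lesssim\eta r_0$.

Define $\Phi=\pi(F+\tilde\chi)$ on $\B_2$, and $\Phi=\Id$ elsewhere. Then $|\Phi-\Id|\lesssim|\tilde\chi|\lesssim\eps$. On $\B(x_0,t/2)$,
\begin{equation}\label{Q}
D\Phi=Q+O(\eta),\qquad A\circ\Phi=\gamma(x_0)\frac{QQ^\top}{\det Q}+O(\eta),\qquad Q=\Id+P(x_0)J,
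\end{equation}
and $\dist(Q,SO(n))\lesssim\delta$. The first formula shows that $\Phi$ is locally bi-Lipschitz with constant $1+O(\delta)$. Being proper, it is a homeomorphism of $\R^n$, with the same constant globally.

Set $r=r_0\circ\Phi^{-1}$, $U=(F+\chi)\circ\Phi^{-1}$, $X=P(U-F)$ and $Z=U-F-X\cdot\nabla F$. Then (ii) holds. By the definition of $\pi$, the vector $F+\tilde\chi-F\circ\Phi$ is annihilated by $P\circ\Phi$. Hence $X\circ\Phi=(P\circ\Phi)(\chi-\tilde\chi)$, and (i) follows from \eqref{loc} and \eqref{Q}. The bound $|\Phi-\Id|\lesssim|\chi|+\eta r_0$ gives (iv).

\emph{Proof of} (iii). If $r_0(x)>1/\lambda\ge d$, a pair attaining the maximum is a bad pair $(x_0,t)$ with $x\in\B(x_0,t)$ and $t=r_0(x_0)>1/\lambda$. Vitali's lemma gives disjoint balls $\B(x_j,t_j)$ of this kind with $|\{r>1/\lambda\}|\lesssim\sum t_j^n$.

Consider one of them, with its matrices $J$ and $Q$, and put $J'=DF(x_j)+J-DF(x_j)Q$. Badness means that $|J'|+\dist(Q,SO(n))\gtrsim\delta$. By \eqref{loc}, \eqref{Q} and (i), in the sense of $L^2$ means over $\B(\Phi(x_j),t_j/8)$,
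\[
\sigma=\gamma(x_j)\Big(\frac{QQ^\top}{\det Q}-\Id\Big)+O(\eta),\qquad DZ=J'Q^{-1}+O(\eta).
\]
Since $n\ne2$, we have $|QQ^\top/\det Q-\Id|\gtrsim\dist(Q,SO(n))$ near $SO(n)$. So on each of these disjoint balls, either $\avg|DZ|^2\gtrsim\delta^2$, or $\sigma$ is within $O(\eta)$ of a constant matrix of size $\gtrsim\delta$.

The balls of the first kind have total volume $\lesssim\delta^{-2}\|\nabla Z\|^2$. Let $V$ be the total volume of the others. A sum $\psi$ of matrix-valued bump functions, one on each of them, satisfies $\langle\sigma,\psi\rangle\gtrsim\delta V$ and $\|\psi\|_{1,\lambda}^2\lesssim V$. Hence $V\lesssim\delta^{-2}\|\sigma\|_{-1,\lambda}^2$.
\end{proof}

From now on we work with this $A$. It satisfies (D), and $B$ is supported in $\overline\B_2$. Since $r$ is $2$-Lipschitz, (i) and Fubini's theorem give
\begin{equation}\label{fub}
\int\psi|\nabla X|^2\lesssim\eta^2\int_{\B_3}\sup_{\B(x,r(x)/8)}\psi\ \mathrm dx,\qquad\psi\ge0 .
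\end{equation}
In particular $\|\sigma\|\lesssim\delta$.

\subsection{The critical frequency}
We measure the perturbation by
\[
m=\sup_{\lambda\ge1}\lambda^{-3/4}\|\mathbf1_{|D|\le\lambda}\sigma\| .
\]
Summing over dyadic frequencies gives $\|\sigma\|_{-1,\lambda}\lesssim\lambda^{3/4}m$. The next lemma plays the role of \cite[Lemma~3.4]{MS}.

\begin{lemma}\label{div}
We have $\eta\|r\|_{L^2(\B_3)}+\|X\|+\|Z\|_{H^1}+\|\diver\sigma\|_{H^{-1}}\lesssim m+d$.
\end{lemma}

\begin{proof}
For smooth $f$,
\begin{equation}\label{lift}
L_A(f+X\cdot\nabla f)-Lf=-\diver\big(\sigma\nabla f+A(\nabla^2f)X\big).
\end{equation}
Taking $f=F$ and using (ii), we get
\begin{equation}\label{Z}
L_AZ=\ell+\diver\big(\sigma\nabla F+A(\nabla^2F)X\big).
\end{equation}
Pair this with $Z$. Since $\partial_jF\cdot Z=0$, we have $\partial_jF\cdot\partial_iZ=-\partial_i\partial_jF\cdot Z$. It follows that $\|Z\|_{H^1}\lesssim d+\|\sigma\|_{H^{-1}}+\|X\|$. On the other hand, (iii) gives
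\[
\|r\|_{L^2(\B_3)}^2\lesssim d^2+\int_d^1t\,|\{r>t\}|\,\mathrm dt\lesssim d^2+\delta^{-2}(m^2+\|Z\|_{H^1}^2).
\]
As $\|X\|\lesssim\eta\|r\|_{L^2(\B_3)}$ and $\eta/\delta=\delta^2$, we can absorb $Z$. This bounds the first three terms. For the last one, expand $\diver(\sigma\nabla F^\alpha)=\diver\sigma\cdot\nabla F^\alpha+\sigma:\nabla^2F^\alpha$ in \eqref{Z}, multiply by $P_\alpha$, and sum.
\end{proof}

Theorem~\ref{thm2} will follow from this estimate.

\begin{proposition}\label{main}
If $\eps$ is small enough, then $m\lesssim|\log d|^{-3/4}$.
\end{proposition}

In proving it we may assume $m^2\ge d$. Let $\tau\ge1$ attain the supremum defining $m$, and put
\[
\omega=\tau^{3/2}m^2=\|\mathbf1_{|D|\le\tau}\sigma\|^2\lesssim\delta^2,\qquad\cE^2=m^2+\delta\omega=(\tau^{-3/2}+\delta)\omega .
\]
Then $\tau\le d^{-2/3}$, so (iii) applies for all $\lambda\le2\tau$. With Lemma~\ref{div} it yields
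\begin{equation}\label{bad}
|\{r>1/(2\tau)\}|+\int_{\B_3}\min(1,\tau r)^2\lesssim\delta^{-2}\omega .
\end{equation}

\subsection{The effective tensor}
Fix a Lipschitz function $\psi_0$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
Y=\psi_0(\tau r)X,\qquad\beta=A\nabla(X-Y),\qquad\tilde\sigma=\sigma-\beta=B+A\nabla Y .
\]
Then $|Y|\lesssim\eta\min(r,1/\tau)$. Both $\nabla Y$ and $\beta$ are $O(|\nabla X|+\eta)$, and they vanish on $\{r>2/\tau\}$ and $\{r\le1/\tau\}$, respectively. From \eqref{fub}, \eqref{bad} and $\eta=\delta^3$ we obtain
\begin{gather}
\tau\big\|(1+|\sigma|+|\tilde\sigma|)Y\big\|+\|\beta\|\lesssim\delta\sqrt\omega,\label{Y1}\\
\|X-Y\|_{L^1}+\big\|(1+|\nabla Y|)\beta\big\|_{L^1}\lesssim\delta\omega .\label{Y2}
\end{gather}
By \eqref{fub}, the mean of $|\nabla Y|^2$ over any ball of radius $1/\tau$ is $O(\eta^2)$. Sobolev's inequality on those balls gives
\begin{equation}\label{Y3}
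\big\||\nabla Y|\varphi\big\|\lesssim\eta\|\varphi\|_{n,\tau}.
\end{equation}

For smooth $f$ define $w_f=Y\cdot\nabla f$ and $\rho_f=L_A(f+w_f)-Lf$. As in \eqref{lift},
\begin{equation}\label{rho}
\begin{split}
\rho_f&=-\diver\big(\tilde\sigma\nabla f+A(\nabla^2f)Y\big)\\
&=-\diver\sigma\cdot\nabla f-\sigma:\nabla^2f+\diver\big(\beta\nabla f-A(\nabla^2f)Y\big).
\end{split}
\end{equation}
We also need the norm
\[
\nn{H}^2=\int\Big(1+\frac\tau{\langle k\rangle}\Big)^{5/4}\langle k/\tau\rangle^{-2n}|\widehat H(k)|^2\,\mathrm dk .
\]
Its weight is temperate uniformly in $\tau$, so multiplication by a fixed test function is uniformly bounded in it.

\begin{lemma}\label{eff}
There is a real symmetric tensor distribution $\cB$, supported in $\overline\B_2$ and of order at most one, such that
\begin{equation}\label{Bform}
\langle\rho_f,f'+w_{f'}\rangle-\langle w_f,Lf'\rangle=\cB(f,f')+\int A(\nabla^2f)Y\cdot(\nabla^2f')Y .
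\end{equation}
Moreover, $\cB=\sigma+\cB'+\cB''$, where
\[
\nn\sigma\lesssim\sqrt\omega,\qquad\nn{\cB'}+\|\cB''\|_{-n,\tau}\lesssim\delta\sqrt\omega,\qquad\|\cB''\|_{L^1}\lesssim\delta\omega .
\]
\end{lemma}

\begin{proof}
Use the first line of \eqref{rho} and the identity $A\nabla(f'+w_{f'})=\gamma\nabla f'+\tilde\sigma\nabla f'+A(\nabla^2f')Y$. The left side of \eqref{Bform} becomes the last term of \eqref{Bform} plus
\[
\mathcal M(f,f')+\int\tilde\sigma^{ij}Y^k(\partial_jf\,\partial_i\partial_kf'+\partial_jf'\,\partial_i\partial_kf).
\]
Here
\[
\mathcal M=\tilde\sigma+\nabla Y^\top\tilde\sigma-\gamma\nabla Y=B+B\nabla Y+\nabla Y^\top B+\nabla Y^\top A\nabla Y
\]
is symmetric. With $T_{ij}=\partial_if\partial_jf'+\partial_jf\partial_if'$, the expression in parentheses equals $\frac12(\partial_iT_{jk}+\partial_kT_{ij}-\partial_jT_{ik})$. So the integral is $\mathcal C(f,f')$, for a symmetric tensor $\mathcal C$ whose entries are linear combinations of first derivatives of the products $\tilde\sigma^{ij}Y^k$.

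Set $\cB=\mathcal M+\mathcal C$ and $\cB''=-\beta-\nabla Y^\top\beta$. By the Leibniz rule,
\[
(\cB')^{kj}=\partial_i(Y^k\sigma^{ij})-Y^k(\diver\sigma)^j-\gamma\partial_kY^j+\mathcal C^{kj}.
\]
Since $\nn{\nabla u}+\nn u\lesssim\tau\|u\|$, all terms but the second are controlled by \eqref{Y1}. By \eqref{Y3}, $\|Y\varphi\|_{H^1}\lesssim\eta\|\varphi\|_{n,\tau}$. Duality and Lemma~\ref{div} then give $\nn{Y\otimes\diver\sigma}\lesssim\tau^{5/8}\eta m\le\eta\sqrt\omega$. The bounds for $\cB''$ follow from \eqref{Y1}--\eqref{Y3}. The bound for $\sigma$ follows from the definition of $m$, because $5/4<3/2$.
\end{proof}

\subsection{Low frequencies}
For $a\in\R^n$ put $|f|_a=\sum_{|\alpha|\le3}\sup_{\B_3}e^{-a\cdot x}|\partial^\alpha f|$. We begin with a linear estimate.

\begin{lemma}\label{lin}
Let $k\ge0$ be an integer. Let $H$ be a real symmetric tensor distribution of order at most one, supported in $\overline\B_2$. Suppose that
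\begin{gather}
|H(h,h')|\le\cD\langle a\rangle^k|h|_a|h'|_{-a},\label{lina}\\
\Big|\sum_\alpha H\big(F^\alpha,G_0(P_\alpha\cdot\varphi)\big)\Big|\le\cD\|\varphi\|_{C^3}\label{linb}
\end{gather}
for all $a\in\R^n$, all harmonic $h,h'\in C^\infty(\overline\B_3)$ and all $\varphi\in C_0^\infty(\B_3;\C^n)$. Then $|\widehat H(\xi)|\le C_k\cD\langle\xi\rangle^{k+4}$.
\end{lemma}

\begin{proof}
Put $H_0=\gamma^{-1}H$. It suffices to estimate $\widehat H_0$. Fix a large $j$ and let $|\xi|$ be large. In \eqref{lina} use the solutions (F2) with phases $|\xi|z$ and $|\xi|z'$, where $z,z'$ are given by (F3) for $v=\xi/|\xi|$.

In \eqref{linb} use $\varphi=\phi e^{-ix\cdot\xi}u$, where $u$ is a unit vector and $\phi=1$ near $\overline\B_2$. As $G_0$ is a classical pseudodifferential operator,
\[
G_0(P_\alpha\cdot\varphi)=|\xi|^{-2}e^{-ix\cdot\xi}\big(\gamma^{-1}P_\alpha\cdot u+O(|\xi|^{-1})\big)
\]
near $\overline\B_2$, with all derivatives of the remainder obeying the same bound. The leading terms in the two inequalities are $|\xi|^2\widehat H_0(\xi)z\cdot z'$ and $-i|\xi|^{-2}\widehat H_0(\xi)u\cdot\xi$. So (F3) gives
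\begin{equation}\label{ell}
|\widehat H_0(\xi)|\le C_j\cD|\xi|^{k+4}+\frac{C_j}{|\xi|}\int\langle\xi-\xi'\rangle^{-j}|\widehat H_0(\xi')|\,\mathrm d\xi' .
\end{equation}
Consequently, for a fixed large $T$,
\[
\sup_\xi\langle\xi\rangle^{-k-4}|\widehat H_0|\le C\cD+C\sup_{|\xi|\le T}|\widehat H_0| .
\]

If the lemma fails, there is a sequence for which the left side is one and $\cD\to0$. The supports are fixed, so a subsequence converges as distributions, and the Fourier transforms converge locally uniformly. The limit $H$ is nonzero and satisfies \eqref{lina} and \eqref{linb} with $\cD=0$. Iterating \eqref{ell} shows that $H\in L^2$, so $H=\mathcal GY_0$ by (F4). By \eqref{pot}, the sum in \eqref{linb} equals $\int Y_0\cdot\varphi$. Hence $Y_0=0$, a contradiction.
\end{proof}

\begin{lemma}\label{low}
Put $\cB_*=\cB+\mathcal GY$. There is $k_0=k_0(n)$ such that
\[
|\widehat\cB_*(\xi)|\lesssim\big(\cE^2+|\log d|^{-2}\big)\langle\xi\rangle^{k_0}.
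\]
\end{lemma}

\begin{proof}
We verify the hypotheses of Lemma~\ref{lin}. Let $\lambda=\langle a\rangle$. By \eqref{rho}, \eqref{Y1} and Lemma~\ref{div},
\begin{equation}\label{res}
\|e^{-a\cdot x}\rho_f\|_{H^{-1}}\lesssim\lambda\cE|f|_a,\qquad\|e^{-a\cdot x}(f+w_f)\|_{H^1(\B_3)}\lesssim\lambda|f|_a .
\end{equation}
For harmonic $h$, formulas \eqref{pot} and \eqref{Bform} give
\begin{equation}\label{Bstar}
\cB_*(h,f)=\langle\rho_h,f+w_f\rangle+O(\cE^2|h|_a|f|_{-a}).
\end{equation}

First consider \eqref{linb}. By (ii), $\rho_F=\ell-L_A\Xi$ with $\Xi=(X-Y)\cdot\nabla F+Z$. Here $\|\Xi\|_{H^1}\lesssim\cE$ and $P\Xi=X-Y$. With $f_\alpha=G_0(P_\alpha\cdot\varphi)$,
\[
\sum_\alpha\langle\rho_{F^\alpha},f_\alpha+w_{f_\alpha}\rangle=O(d\|\varphi\|_{C^3})-\int(X-Y)\cdot\varphi-\sum_\alpha\langle\Xi^\alpha,\rho_{f_\alpha}\rangle .
\]
This is $O(\cE^2\|\varphi\|_{C^3})$ by \eqref{Y2}, \eqref{res} and $d\le m^2$.

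For \eqref{lina} we claim that there are $k_1=k_1(n)\ge2$ and $c_0>0$ such that
\begin{equation}\label{carl}
\|e^{-a\cdot x}v\|_{H^1}\lesssim\lambda^{k_1}\|e^{-a\cdot x}L_Av\|_{H^{-1}}\qquad\text{if }\lambda^{k_1}\cE\le c_0,
\end{equation}
for $v\in H^1$ supported in $\overline\B_2$. Let $j=n+3$. Given $\varphi\in C_0^\infty(\B_3)$, solve $Lf=e^{-a\cdot x}\varphi$ with $|f|_{-a}\lesssim\lambda^{j+3}\|\varphi\|_{H^j}$. This is possible by (F2) for large $|a|$, and by using $G_0$ otherwise. Then
\[
\langle v,e^{-a\cdot x}\varphi\rangle=\langle L_Av,f+w_f\rangle-\langle v,\rho_f\rangle,
\]
so
\[
\|e^{-a\cdot x}v\|_{H^{-j}}\lesssim\lambda^{j+4}\big(\|e^{-a\cdot x}L_Av\|_{H^{-1}}+\cE\|e^{-a\cdot x}v\|_{H^1}\big).
\]
The weighted energy inequality, followed by interpolation of $L^2$ between $H^1$ and $H^{-j}$, gives
\[
\|e^{-a\cdot x}v\|_{H^1}\lesssim\|e^{-a\cdot x}L_Av\|_{H^{-1}}+\lambda^{j+1}\|e^{-a\cdot x}v\|_{H^{-j}} .
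\]
These two estimates prove \eqref{carl}.

Let $h,h'$ be harmonic with $|h|_a=|h'|_{-a}=1$, and let $u$ be given by (D). Then $v=h+w_h-u$ is supported in $\overline\B_2$, and $L_Av=\rho_h-L_Au$. Thus
\[
\langle\rho_h,h'+w_{h'}\rangle=\langle v,\rho_{h'}\rangle+\langle L_Au,h'+w_{h'}\rangle .
\]
If $\lambda^{k_1}\cE\le c_0$, this is $O(\lambda^{k_1+2}\cE^2+e^{C\lambda}d)$ by \eqref{res} and \eqref{carl}. In all cases it is $O(\lambda^2\cE)$ by \eqref{res}. Use the second bound when $\lambda^{k_1}\cE>c_0$ or $e^{C\lambda}>d^{-1/2}$, and the first one otherwise. We get the bound $O(\lambda^{k_1+2}(\cE^2+|\log d|^{-2}))$ for every $a$. With \eqref{Bstar}, this gives \eqref{lina}.
\end{proof}

\subsection{Green's operators}\label{sec-green}
Until the last subsection, $\tau$ is large, $a\in\R^n$ has length $0$ or $\tau$, and $\kappa\in(0,1)$ is a small parameter. Put $q=\gamma^{-1/2}\Delta\gamma^{1/2}$ and $p(\xi)=(\xi-ia)\cdot(\xi-ia)$. Then
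\[
e^{-a\cdot x}\gamma^{-1/2}L\gamma^{-1/2}e^{a\cdot x}=p(D)+q .
\]
Let $\mathcal X^j$ and $\mathcal Y^j$ be the spaces with norms $\||p(D)|^{1/2}f\|_{j,\tau}$ and $\||p(D)|^{-1/2}f\|_{j,\tau}$. The integral of $|p|^{-1}$ over any unit ball is $O(\langle a\rangle^{-1})$. The Cauchy--Schwarz inequality on the Fourier side and duality therefore give, as in \cite{HT},
\begin{equation}\label{mult}
\|\phi f\|_{j,\tau}\le C_{\phi,j}\langle a\rangle^{-1/2}\|f\|_{\mathcal X^j},\qquad\|\phi f\|_{\mathcal Y^j}\le C_{\phi,j}\langle a\rangle^{-1/2}\|f\|_{j,\tau}
\end{equation}
for $\phi\in C_0^\infty$. Hence $(p+q)^{-1}\colon\mathcal Y^0\to\mathcal X^0$ exists and is uniformly bounded. For $|a|=\tau$ this follows from a Neumann series, and for $a=0$ from the positivity of $L$.

A superscript $\flat$ indicates that $q$ is replaced by $0$. We have $|p+4\tau^2|\asymp\tau^2\langle\xi/\tau\rangle^2$. By \eqref{mult} and a Neumann series, $T=4\tau^2(p+q+4\tau^2)^{-1}$ raises $j$ by two in each of the scales $\mathcal X^j$, $\mathcal Y^j$ and $\|\cdot\|_{j,\tau}$, with uniform bounds. In the same norms, $T-T^\flat=O(1/\tau)$.

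For an operator $U$ write $U^\sharp=\gamma^{-1/2}e^{a\cdot x}Ue^{-a\cdot x}\gamma^{-1/2}$, and define
\[
G_a=\big((p+q)^{-1}\big)^\sharp,\qquad\Gamma=\Big(\frac1{4\tau^2}\sum_{j=1}^{4n}T^j\Big)^\sharp,\qquad S_a=G_a-\Gamma=\big(T^{2n}(p+q)^{-1}T^{2n}\big)^\sharp .
\]
The kernel of $\Gamma$ is symmetric and does not depend on $a$. Indeed, $p+q+4\tau^2$ is invertible on $L^2$ for all $|a|\le\tau$, so its inverse is the conjugate of the ordinary resolvent. On test functions $LG_a=G_aL=\Id$. Therefore the kernel of
\[
R_a=G_a-G_0=S_a-S_0
\]
is harmonic in each variable.

Let $\mathcal H=H^{n+3}(\B_3)$ and $W=|p(D)|^{-1/2}\langle D/\tau\rangle^{-4n}$. The multiplier $W$ is even, and is the same for $a$ and $-a$. The map $I_a\varphi=\gamma^{-1/2}e^{a\cdot x}W\varphi$ is Hilbert--Schmidt from $L^2(\R^n)$ to $\mathcal H$. Let $\Pi$ be the Fourier projection onto $\{|p|\ge\kappa\tau^2\}$.

\begin{lemma}\label{green}
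We have $S_a=I_aO_aI_{-a}^\top$ and $S_a^\flat=I_aO_a^\flat I_{-a}^\top$, where
\[
\|O_a\|+\|O_a^\flat\|\lesssim1,\qquad\|\Pi(O_a-O_a^\flat)\|\lesssim\kappa^{-1/2}\tau^{-1}.
\]
The tensor $\Theta_a(x)=\nabla_x\nabla_{x'}R_a(x,x')|_{x'=x}$ satisfies $\|\Theta_a\|_{C^j(\B_3)}\le C_j\tau^n$ for all $j$.
\end{lemma}

\begin{proof}
The operator $T^{2n}(p+q)^{-1}T^{2n}$ maps $\mathcal Y^{-4n}$ to $\mathcal X^{4n}$, which gives the factorization and the first bound. For the second, use $T-T^\flat=O(1/\tau)$ and $(p+q)^{-1}-p^{-1}=-p^{-1}q(p+q)^{-1}$. The map $\Pi p^{-1}\colon L^2\to\mathcal X^0$ has norm at most $\kappa^{-1/2}\tau^{-1}$, and $q\colon\mathcal X^0\to L^2$ is bounded.

Let $W(\xi)$ be the symbol of $W$. Then $\int W(\xi)^2(\tau+|\xi|)^2\,\mathrm d\xi\lesssim\tau^n$, so $\nabla_x\nabla_{x'}S_a=O(\tau^n)$ on the diagonal. Differentiation along the diagonal annihilates $e^{a\cdot(x-x')}$ and amounts to commuting $T^{2n}(p+q)^{-1}T^{2n}$ with derivatives. Such commutators only insert derivatives of $q$, and by \eqref{mult} they obey the same bounds.
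\end{proof}

For $|a|=\tau$, a partial Fourier transform in $a^\perp$ gives Faddeev's formula
\begin{equation}\label{fad}
R_a^\flat(x,x')=-\gamma(x)^{-1/2}\gamma(x')^{-1/2}\int e^{\zeta\cdot(x-x')}\,\mathrm d\nu_a(\zeta).
\end{equation}
Here $\nu_a$ is the image of the measure $(2\pi)^{1-n}\mathrm d\theta/(2|\theta|)$ on $\{\theta\in a^\perp:|\theta|<\tau\}$ under $\theta\mapsto\zeta=|\theta|a/\tau+i\theta$. Indeed, at transversal frequency $|\theta|<\tau$ the Green's function $e^{-|\theta||t|}/(2|\theta|)$ is replaced by $(e^{-|\theta||t|}-e^{|\theta|t})/(2|\theta|)$, and at larger frequencies it is unchanged.

Let $\E$ denote the average over $|a|=\tau$. In statements about $a=0$ it is to be ignored. The average of the integral in \eqref{fad} is a radial solution of Laplace's equation, hence a constant. Thus
\begin{equation}\label{mean}
\E R_a^\flat=-c_n\tau^{n-2}\,\gamma^{-1/2}\otimes\gamma^{-1/2}.
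\end{equation}

\subsection{Main identity}
The operator $\nabla\Gamma\diver$ is uniformly bounded on $L^2(e^{-2a\cdot x}\mathrm dx)$, and $\nabla G_0\diver$ is bounded on $L^2$. Since $|B|\lesssim\delta$, Neumann series define
\[
V=L_B(1+\Gamma L_B)^{-1},\qquad V_0=L_B(1+G_0L_B)^{-1}.
\]
We regard them as symmetric forms on $H^1(\B_3)$. They satisfy
\begin{equation}\label{Vop}
|V(f,f')|\lesssim\delta\|e^{-a\cdot x}\nabla f\|_{L^2(\B_2)}\|e^{a\cdot x}\nabla f'\|_{L^2(\B_2)},
\end{equation}
and the same bound with $a=0$ holds for $V_0$. Put $\Det_a=\det(1+S_aV)$. For Fredholm determinants and trace ideals we refer to \cite{Sim}.

\begin{lemma}\label{det}
There is $c_1>0$ such that $\Det_a=(1+O(d^{1/2}))\Det_0\ne0$ whenever $\tau\le c_1|\log d|$.
\end{lemma}

\begin{proof}
On $H^1(\B_3)$ we have
\[
1+S_aV=(1+G_aL_B)(1+\Gamma L_B)^{-1}=(1+R_aV_0)(1+S_0V),
\]
and $1+S_0V$ is invertible. Let $h,h'$ be harmonic, and let $u$ be given by (D). Then $(1+G_0L_B)u=h+G_0L_Au$ and $L_Bu=L_Au-L(u-h)$. Hence
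\[
V_0(h,h')=\langle L_Au,h'\rangle-V_0(G_0L_Au,h')=O\big(d\|h\|_{H^1}\|h'\|_{H^1}\big).
\]
The range of $R_a$ consists of harmonic functions, so $\det(1+R_aV_0)$ may be computed on that subspace. The kernel of $R_a$ is also harmonic in its second variable, and its trace norm is at most $e^{C\tau}$ by Lemma~\ref{green}. The restriction of $R_aV_0$ therefore has trace norm $O(e^{C\tau}d)$.
\end{proof}

\subsection{Expansion of the determinant}
For a bounded form $U$ on $\mathcal H$, put $K[U]=I_{-a}^\top UI_a$. This is a trace class operator on $L^2(\R^n)$, and $\Det_a=\det(1+O_aK[V])$. Set
\[
\mu=\omega\tau^n,\qquad\cQ=V-\cB .
\]

\begin{lemma}\label{schat}
{\rm(a)} Let $U(f,f')=\int b\,\partial^\alpha f\,\partial^{\alpha'}f'$, where $b$ is supported in $\overline\B_2$ and $|\alpha|,|\alpha'|\le1$. Put $j=2-|\alpha|-|\alpha'|$. Then
\begin{gather*}
\E\|K[U]\|_\HS^2+\kappa^{-1/8}\,\E\|K[U]-\Pi K[U]\Pi\|_\HS^2\lesssim\tau^{n-2j}\nn b^2,\\
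\|\Pi K[U]\Pi\|_\HS^2\lesssim\kappa^{-2}\tau^n\|b\|^2 .
\end{gather*}
{\rm(b)} If $U=\cQ$ or $U=\cB''$, then
\[
\|K[U]\|_{\tr}+\kappa^{-1/16}\big(\|(1-\Pi)K[U]\|_{\tr}+\|K[U](1-\Pi)\|_{\tr}\big)\lesssim\mu .
\]
Also, $|\cQ(\gamma^{-1/2},\gamma^{-1/2})|\lesssim\omega$.
\end{lemma}

\begin{proof}
(a) On the Fourier side, the kernel of $K[U]$ is bounded by a finite sum of terms
\[
W(\xi)W(\xi')(\tau+|\xi|)^{|\alpha|}(\tau+|\xi'|)^{|\alpha'|}\,|\widehat{\phi b}(\xi'-\xi)|
\]
with fixed test functions $\phi$. This gives the second estimate. For the first, rescale so that $\tau=1$. We claim that
\[
\E\int\frac{\langle\xi\rangle^{3-8n}\langle\xi+k\rangle^{3-8n}}{|p(\xi)|^{9/8}|p(\xi+k)|}\,\mathrm d\xi\lesssim(1+|k|^{-1})^{5/4}\langle k\rangle^{-2n}.
\]
The factor $\langle k\rangle^{-2n}$ comes from the numerator.

If $|a|=1$, then $|p(\xi)-p(\xi+k)|\ge2|a\cdot k|$. The reciprocal of the denominator is therefore at most
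\[
|a\cdot k|^{-1/4}\big(|p(\xi)|^{-15/8}+|p(\xi+k)|^{-15/8}\big).
\]
Now $|p|^{-15/8}$ is locally integrable, since $p$ vanishes simply in codimension two, and $\E|a\cdot k|^{-1/4}\lesssim|k|^{-1/4}$. If $a=0$, integrate first along a three-dimensional subspace containing $k$, and use $\int_{\R^3}|\xi|^{-9/4}|\xi+k|^{-2}\mathrm d\xi=C|k|^{-5/4}$. This proves the claim.

The extra factor $|p|^{-1/8}$ accounts for the gain $\kappa^{1/8}$. After undoing the scaling, we may replace $|k|$ by $\langle k\rangle$ in the weight, because $b$ has fixed compact support and $5/4<n$. This proves (a).

(b) We have $\Gamma L=1-T_*$ and $L\Gamma=1-T_*^\top$, where $T_*$ is the conjugate of $T^{4n}$ by $\gamma^{-1/2}e^{a\cdot x}$. Put $e_f=\Gamma\rho_f+T_*w_f$. Since $L_B(f+w_f)=\rho_f-Lw_f$, we get
\[
(1+\Gamma L_B)(f+w_f)=f+e_f,\qquad V(f+e_f)=\rho_f-Lw_f .
\]
Apply the last identity to $f$ and to $f'$, and use the symmetry of $V$. This gives
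\begin{align*}
V(f,f')={}&\langle\rho_f,f'+w_{f'}\rangle-\langle w_f,Lf'\rangle\\
&+\langle LT_*w_f-T_*^\top\rho_f,w_{f'}\rangle-\langle e_f,\rho_{f'}\rangle+V(e_f,e_{f'}).
\end{align*}
By \eqref{Bform}, \eqref{Vop} and the mapping properties of $T$, it follows that
\[
|\cQ(f,f')|+|\cB''(f,f')|\lesssim\mathcal N_a(f)\,\mathcal N_{-a}(f'),
\]
where $\mathcal N_a$ is the Hilbert seminorm given by
\[
\mathcal N_a(f)^2=\tau^{-2}\|e^{-a\cdot x}\rho_f\|_{-1,\tau}^2+\int e^{-2a\cdot x}\Big(|Y|^2(\tau^2|\nabla f|^2+|\nabla^2f|^2)+|\cB''||\nabla f|^2\Big).
\]
For $f_\xi=\gamma^{-1/2}e^{(a+i\xi)\cdot x}$, the second line of \eqref{rho}, the bound $\|\sigma\|_{-1,\tau}\lesssim\sqrt\omega$, \eqref{Y1}, and Lemmas~\ref{div} and \ref{eff} give
\[
\mathcal N_a(f_\xi)\lesssim(|a|+\langle\xi\rangle)\langle\xi/\tau\rangle^2\sqrt\omega .
\]
The case $a=\xi=0$ is the last assertion.

The squared Hilbert--Schmidt norm of $I_a$, with $\mathcal N_a$ on its target, is
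\[
(2\pi)^{-n}\int W(\xi)^2\mathcal N_a(f_\xi)^2\,\mathrm d\xi\lesssim\mu .
\]
The part of this integral over $\{|p|<\kappa\tau^2\}$ is $O(\kappa^{1/8}\mu)$. Thus $K[U]$ factors through two such Hilbert--Schmidt maps and a bounded operator, which proves (b).
\end{proof}

We write $o(\mu)$ for a quantity whose ratio to $\mu$ tends to zero, uniformly in $g$ and $d$, when first $\delta\to0$ and $\tau\to\infty$, and then $\kappa\to0$. Define
\[
\sigma_0=\gamma^{-1}\sigma,\qquad\mathfrak s(f,f')=\sigma_0(\gamma^{1/2}f,\gamma^{1/2}f').
\]
The forms $\mathfrak s$ and $\sigma$ differ by terms with fewer derivatives.

\begin{lemma}\label{expand}
We have
\[
\E\log|\Det_a|\le\E\Re\Big(\tr(S_aV)-\tfrac12\tr(S_a^\flat\mathfrak s)^2\Big)+o(\mu).
\]
For $a=0$ this holds with equality.
\end{lemma}

\begin{proof}
Write $O=O_a$, $K=K[V]$ and $K_\Pi=\Pi K\Pi$. Decompose $K=K_1+K_2+K_3$, where
\[
K_1=K[\mathfrak s],\qquad K_2=K[\sigma-\mathfrak s+\cB'],\qquad K_3=K[\cQ+\cB''].
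\]
By Lemmas~\ref{eff} and \ref{schat}, $\E\|K_1\|_\HS^2+\|K_3\|_{\tr}\lesssim\mu$ and $\E\|K_2\|_\HS^2=o(\mu)$. The same lemmas give
\[
K-K_\Pi=U_1+U_2,\qquad\|U_1\|_{\tr}+\E\|U_2\|_\HS^2=o(\mu),
\]
with $U_1=K_3-\Pi K_3\Pi$.

By \eqref{Vop} and \eqref{Y3}, both $K_\Pi$ and $\Pi K[\tilde\sigma]\Pi$ have norm $O(\delta/\kappa)$. Their difference is $U=\Pi K[\beta+\cB']\Pi+\Pi K_3\Pi$. Pairing this formula with $U$ gives
\[
\|U\|_\HS^2\le\|U\|_\HS\,\|\Pi K[\beta+\cB']\Pi\|_\HS+\|U\|\,\|K_3\|_{\tr}.
\]
By \eqref{Y1} and Lemma~\ref{schat}, $\E\|U\|_\HS^2=o(\mu)$. Since $\tilde\sigma=\sigma-\beta$, we conclude that
\begin{equation}\label{KPi}
\E\|K_\Pi-K_1\|_\HS^2=o(\mu),\qquad\|K_\Pi\|\lesssim\delta/\kappa .
\end{equation}

Now factor
\[
\Det_a=\det(1+OK_\Pi)\det(1+\mathcal Z),\qquad\mathcal Z=(1+OK_\Pi)^{-1}O(U_1+U_2).
\]
The logarithm of the first factor is given by its power series:
\[
\log|\det(1+OK_\Pi)|=\Re\tr(OK_\Pi)-\tfrac12\Re\tr(OK_\Pi)^2+O\big(\|K_\Pi\|\|K_\Pi\|_\HS^2\big).
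\]
By Lemma~\ref{green} and \eqref{KPi}, $\E\tr(OK_\Pi)^2=\E\tr(O_a^\flat K_1)^2+o(\mu)$, and $\tr(O_a^\flat K_1)^2=\tr(S_a^\flat\mathfrak s)^2$.

For the second factor we use the inequality
\[
\log|1+z|-\Re z\le C\min(|z|,|z|^2)\le C'(|z'|+|z''|^2),\qquad z=z'+z'' .
\]
The eigenvalues of $\mathcal Z$ are its diagonal entries in an orthonormal Schur system. Splitting these entries according to $U_1+U_2$, and using Lidskii's theorem, we get
\[
\log|\det(1+\mathcal Z)|\le\Re\tr\mathcal Z+C\big(\|U_1\|_{\tr}+\|U_2\|_\HS^2\big).
\]
Also,
\[
\tr\mathcal Z=\tr O(K-K_\Pi)+O\big(\|U_1\|_{\tr}+\|K_\Pi\|_\HS\|U_2\|_\HS\big).
\]
Adding the two factors and averaging proves the inequality.

If $a=0$, then $\|K\|\lesssim\delta$ by \eqref{Vop} and \eqref{mult}, so $\|\mathcal Z\|\le1/2$. For $|z|\le1/2$ the bound on $\log|1+z|-\Re z$ holds in absolute value, and we obtain equality.
\end{proof}

\begin{lemma}\label{linear}
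We have $\E\tr(R_aV)=o(\mu)+O(\tau^n|\log d|^{-2})$.
\end{lemma}

\begin{proof}
Write $V=\cB+\cQ$. The kernel of $R_a$ is harmonic in both variables, so \eqref{pot} gives $\tr(R_a\cB)=\tr(R_a\cB_*)=\langle\cB_*,\Theta_a\rangle$. By Lemmas~\ref{low} and \ref{green}, this is $O(\tau^n\cE^2+\tau^n|\log d|^{-2})$, and $\tau^n\cE^2=(\tau^{-3/2}+\delta)\mu$.

For $|a|=\tau$ and for $a=0$,
\[
\tr\big((S_a-S_a^\flat)\cQ\big)=\tr\big((O_a-O_a^\flat)K[\cQ]\big)=o(\mu).
\]
To see this, insert $\Pi+(1-\Pi)$ and apply Lemmas~\ref{green} and \ref{schat}(b). Finally, $\E\tr(R_a^\flat\cQ)=O(\tau^{n-2}\omega)$ by \eqref{mean} and Lemma~\ref{schat}(b).
\end{proof}

\subsection{The sign of the quadratic term}
\begin{lemma}\label{sign}
If $\delta$ is small and $\tau$ is large, then
\[
\E\tr(S_a^\flat\mathfrak s)^2-\tr(S_0^\flat\mathfrak s)^2\gtrsim\mu .
\]
\end{lemma}

\begin{proof}
We have $S_a^\flat=S_0^\flat+R_a^\flat$. The cross term has average zero by \eqref{mean}, because $\mathfrak s$ annihilates $\gamma^{-1/2}$. By \eqref{fad}, the left side therefore equals
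\[
\E\iint\Psi(\zeta,\zeta')\,\mathrm d\nu_a(\zeta)\,\mathrm d\nu_a(\zeta'),\qquad\Psi(\zeta,\zeta')=\sigma_0(e^{x\cdot\zeta},e^{-x\cdot\zeta'})\,\sigma_0(e^{x\cdot\zeta'},e^{-x\cdot\zeta}).
\]
Averaging over $a$ amounts to replacing $\Psi$ by its average $\Psi_0$ over simultaneous rotations of $\zeta$ and $\zeta'$. We now use Weyl's unitary trick. The function $\Psi_0$ is entire and invariant under $SO(n)$, so it is invariant under $SO(n,\C)$.

On the support of $\nu_a\otimes\nu_a$ both vectors are null, and
\[
\zeta\cdot\zeta'=|\theta||\theta'|-\theta\cdot\theta'=2t^2
\]
with $t>0$ almost everywhere. By Witt's theorem, and since $n\ge3$, an element of $SO(n,\C)$ maps $(\zeta,\zeta')$ to $(t(e_1+ie_2),t(e_1-ie_2))$. When $\zeta'=\bar\zeta$, the two factors in $\Psi$ are complex conjugates, because $\sigma_0$ is real. Hence
\[
\Psi_0(\zeta,\zeta')=t^4\avg_{u,v}\big|\widehat\sigma_0(-2tv)(u+iv)\cdot(u-iv)\big|^2\ge0,
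\]
where the average is over orthonormal pairs $u,v\in\R^n$.

The distribution of $t/\tau$ under $\nu_a\otimes\nu_a$ is $\tau^{2n-4}$ times a fixed measure. That measure dominates a multiple of Lebesgue measure on $[1/8,3/4]$, since $t/\tau=\tau^{-1}\sqrt{|\theta||\theta'|}\sin(\angle(\theta,\theta')/2)$ is a submersion onto $(0,1)$ on the set where $0<\angle(\theta,\theta')<\pi$. Passing to the variable $k=-2tv$, we find that the left side in the lemma is $\gtrsim\tau^n\mathcal J$, where
\[
\mathcal J=\int_\Omega\avg_{u\perp v}\big|\widehat\sigma_0(k)(u+iv)\cdot(u-iv)\big|^2\mathrm dk,\qquad v=-\frac k{|k|},
\]
and $\Omega=\{\tau/4\le|k|\le3\tau/2\}$.

For every complex matrix $S$ and unit vector $v$,
\[
|S|^2\lesssim\avg_{u\perp v}|S(u+iv)\cdot(u-iv)|^2+|S^\top v|^2+|S-S^\top|^2,
\]
because the right side vanishes only for $S=0$. Lemma~\ref{div} gives $\|\diver\sigma_0\|_{H^{-1}}\lesssim m$. As $\cB$ is symmetric, Lemma~\ref{eff} gives $\|\sigma_0-\sigma_0^\top\|_{-n,\tau}\lesssim\delta\sqrt\omega$. Thus
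\[
\|\mathbf1_\Omega(D)\sigma_0\|^2\lesssim\mathcal J+(\tau^{-3/2}+\delta^2)\omega .
\]

On the other hand, the choice of $\tau$ implies $\|\mathbf1_{\tau/2<|D|\le\tau}\sigma\|^2\ge(1-2^{-3/2})\omega$. Write $\sigma=\gamma\sigma_0$. Since $\widehat{\gamma-1}$ decays rapidly, the frequencies of $\sigma_0$ outside $\Omega$ contribute $O(\tau^{-1}\|\sigma_0\|_{-1,\tau})=O(\tau^{-1}\sqrt\omega)$ to this norm. So $\|\mathbf1_\Omega(D)\sigma_0\|^2\gtrsim\omega$, and $\mathcal J\gtrsim\omega$.
\end{proof}

\subsection{Completion of the proof}
\begin{proof}[Proof of Proposition~\ref{main}]
If $\tau>c_1|\log d|$, then $m=\tau^{-3/4}\sqrt\omega\lesssim|\log d|^{-3/4}$, as required. Assume from now on that $\tau\le c_1|\log d|$.

For large $\tau$, Lemmas~\ref{det} and \ref{expand}--\ref{sign} give, with a fixed $c_2>0$,
\[
-Cd^{1/2}\le\E\log|\Det_a|-\log|\Det_0|\le-c_2\mu+o(\mu)+C\tau^n|\log d|^{-2}.
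\]
Choose $\kappa$, and then $\tau_0$ and $\delta_0$, so that the term $o(\mu)$ is at most $c_2\mu/2$ for $\tau\ge\tau_0$ and $\delta\le\delta_0$. In that range we obtain $m^2\le\omega\lesssim|\log d|^{-2}$.

It remains to consider $\tau<\tau_0$. By Lemma~\ref{eff} and \eqref{Y1}, $\|\cB_*-\sigma\|_{-n,\tau}\lesssim\delta\sqrt\omega$. Lemma~\ref{low} then gives
\[
\sqrt\omega=\|\mathbf1_{|D|\le\tau}\sigma\|\lesssim\delta\sqrt\omega+\tau_0^{k_0+n}\big(\omega+|\log d|^{-2}\big).
\]
Recall that $\sqrt\omega\lesssim\delta$. After decreasing $\eps$ once more, we can absorb both terms containing $\omega$. Thus $m\le\sqrt\omega\lesssim|\log d|^{-2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Fix $\eps$ as in Proposition~\ref{main}, choose $\eps_0$ accordingly, and take $\Phi$ from Lemma~\ref{gauge}. The first estimate follows from (iv), Lemma~\ref{div} and Proposition~\ref{main}.

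For $\varphi\in C_0^\infty(\B_2)$ let $f=G_0\varphi$, so that $\|f\|_{C^3(\B_3)}\lesssim\|\varphi\|_{C^3}$. By \eqref{lift} and Lemma~\ref{div}, the distribution $L_A(f+X\cdot\nabla f-L_A^{-1}\varphi)$ is supported in $\overline\B_2$ and has $H^{-1}$ norm $O((m+d)\|\varphi\|_{C^3})$. The same bound holds for $\|X\cdot\nabla f\|$. The energy estimate gives
\[
\|L_A^{-1}\varphi-G_0\varphi\|_{L^2(\B_2)}\lesssim(m+d)\|\varphi\|_{C^3}\lesssim|\log d|^{-3/4}\|\varphi\|_{C^3}.\qedhere
\]
\end{proof}

\end{document}
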